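# Finite-time Singularities in Three-dimensional Phase-field Models of Tumor Growth with Non-degenerate Mobility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth solutions of the three-dimensional Cahn–Hilliard equation can break down in finite time, even though the concentration-dependent mobility is smooth and lies between two positive constants. The phase field stays bounded and away from the pure phases, but loses continuity in a self-similar way. This happens in every smooth bounded domain and for every smooth potential, including the quartic and logarithmic ones. The same singularity occurs in local and nonlocal phase-field models of tumor growth and ECM degradation. The proof rests on an exact self-similar solution, made of a ring of small droplets that shrink while they attract each other.

## 1. Introduction

Phase-field models describe a tumor by a volume fraction that obeys an equation of Cahn–Hilliard type [9, 19]. Cells move more easily in some parts of the tissue than in others, so the mobility depends on the volume fraction. Fritz, Lima, Nikolić, Oden and Wohlmuth [8] coupled such an equation to nutrients, necrotic cells, matrix-degrading enzymes (MDE) and the extracellular matrix (ECM). For mobilities between two positive constants they constructed global weak solutions in two and three dimensions. Their theorem leaves open whether a smooth tumor profile stays smooth.

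The question already arises for the Cahn–Hilliard equation alone. Barrett and Blowey [1], building on Elliott and Garcke [7], obtained global weak solutions and, in three dimensions, strong solutions for a short time. Schimperna [15] studied the long-time dynamics without assuming uniqueness. Conti, Galimberti, Gatti and Giorgini [3] settled the two-dimensional case for the logarithmic potential: with a positive $C^2$ mobility, weak solutions are unique and regular at all positive times. In three dimensions, global strong solutions are known for data close to energy minimizers; see the account in [4]. To our knowledge, the problem for general smooth data has remained open.

In this work we show that the answer in three dimensions is negative. We construct a smooth, uniformly positive mobility for which smooth solutions become singular in finite time. The mobility does not depend on the domain or the potential, and the singularity persists under all the couplings of the tumor model.

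The mechanism is as follows. A narrow range of values with very low mobility acts as a membrane. It encloses droplets, which leak slowly and shrink. Heuristically, a single droplet cannot collapse to a singularity, because it raises the level of its surroundings until the contrast disappears. This rise is weighted by the Laplacian of the biharmonic heat kernel, which changes sign. We therefore place many droplets on a circle where the weight vanishes. Their mutual attraction contracts the circle, and the mobility inside the droplets is tuned so that the circle and the droplets shrink at the same rate.

The models are described in Section 2, and notation and auxiliary results in Section 3. The theorems are stated in Section 4. The self-similar solution is constructed in Section 5 and transferred to bounded domains in Section 6. Section 7 contains concluding comments.

## 2. Models of Tumor Growth and ECM Degradation

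Let $\phi_T,\phi_N,\phi_\sigma,\phi_M,\theta$ denote the tumor, necrotic, nutrient, MDE and ECM fields. We consider the system analyzed in [8], with constant diffusivities and a mobility depending on $\phi_T$:

$$
\begin{aligned}
\partial_t\phi_T&=\operatorname{div}(m(\phi_T)\nabla\mu)-\operatorname{div}\big(g(\phi_T,\phi_N)G(\theta)\big)+\phi_\sigma f_1(\phi_T,\phi_N)-\lambda_T^{\rm apo}\phi_T-\lambda_N^{\rm dec}\phi_N,\\
\mu&=\Psi'(\phi_T)-\varepsilon_T^2\Delta\phi_T-\chi_C\phi_\sigma+\delta_T\phi_T,\\
\partial_t\phi_N&=\mathscr S(\sigma_{VN}-\phi_\sigma)f_2(\phi_T,\phi_N)-\lambda_N^{\rm deg}\phi_N,\\
\partial_t\phi_\sigma&=D_\sigma(\delta_\sigma^{-1}\Delta\phi_\sigma-\chi_C\Delta\phi_T)+(\phi_T-\phi_N)f_3(\phi_\sigma),\\
\partial_t\phi_M&=D_M\Delta\phi_M+\theta f_4(\phi_T,\phi_N,\phi_\sigma,\phi_M)-\lambda_M^{\rm pro}\phi_M,\\
\partial_t\theta&=-\theta f_5(\phi_M).
\end{aligned}\tag{2.1}
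$$

Here $G(\theta)=\nabla\theta$ in the local model and $G(\theta)=k*\theta$ in the nonlocal model. The boundary conditions are

$$\partial_n\phi_T=\partial_n\phi_\sigma=\partial_n\phi_M=m\,\partial_n\mu-g\,G(\theta)\cdot n=0. \tag{2.2}$$

Without the couplings, (2.1)–(2.2) reduces to the Cahn–Hilliard problem

$$\partial_t\phi_T=\operatorname{div}(m(\phi_T)\nabla\mu),\qquad \mu=\Psi'(\phi_T)-\varepsilon_T^2\Delta\phi_T,\qquad \partial_n\phi_T=\partial_n\mu=0. \tag{2.3}$$

## 3. Notation and auxiliary results

We write $B_r$ for the ball of radius $r$ about the origin of $\mathbb R^3$, $\langle\cdot,\cdot\rangle$ for the integral pairing, and $\Phi(x)=1/(4\pi|x|)$. The space $\dot H^1$ consists of the functions in $L^6(\mathbb R^3)$ with gradient in $L^2$.

### 3.1. Helpful inequalities

On smooth bounded domains of $\mathbb R^3$ we use the Agmon and Gagliardo–Nirenberg inequalities

$$|v|_{L^\infty}\le C|v|_{L^2}^{1/4}|v|_{H^2}^{3/4},\tag{3.1}$$

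$$|\nabla v|_{L^4}^2\le C|v|_{L^\infty}|v|_{H^2},\qquad |\nabla v|_{L^8}|\nabla^3v|_{L^{8/3}}\le C|v|_{L^\infty}|v|_{H^4}.\tag{3.2}$$

On $\mathbb R^3$, (3.1) holds with $|\nabla^2v|_{L^2}$ in place of $|v|_{H^2}$.

We also use Stampacchia's lemma [10, Lemma II.B.1]. If $\omega\ge0$ is nonincreasing and $\omega(l')\le C(l'-l)^{-3}\omega(l)^{3/2}$ for $l'>l\ge0$, then $\omega$ vanishes beyond a level depending only on $C$ and $\omega(0)$.

### 3.2. The biharmonic flow in similarity variables

Let $\Gamma_t(y)=t^{-3/4}\Gamma(t^{-1/4}y)$ be the kernel of $e^{-t\Delta^2}$ on $\mathbb R^3$. The function $\Gamma$ is radial and Schwartz. Set

$$L=\Delta^2+\tfrac14y\cdot\nabla,\qquad P_\tau F(y)=(\Gamma_{1-\tau}*F)(\tau^{1/4}y),\quad 0\le\tau\le1 .$$

Then $L^*\Gamma=0$, $\ \tau\partial_\tau P_\tau=LP_\tau=P_\tau L$, $\ P_1F=F$ and $P_0F=\langle\Gamma,F\rangle$. Hence, for bounded continuous $F$,

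$$\mathcal GF=\int_0^1\big(P_\tau F-\langle\Gamma,F\rangle\big)\frac{d\tau}\tau\qquad\text{solves}\qquad L\mathcal GF=F-\langle\Gamma,F\rangle. \tag{3.3}$$

**Lemma 1.** *Let $|Y|\le R_0$ and $0<\epsilon<1$, and let $F$ be continuous with*

$$|F(y)|\le\epsilon(1+|y|)(\epsilon+|y-Y|)^{-2}.$$

*Then $|\nabla\mathcal GF|\le C\epsilon$ and $|\nabla^2\mathcal GF|+|\nabla^3\mathcal GF|\le C$ on $B_{R_0}$. If $\langle\Gamma,F\rangle=0$, then $|\mathcal GF|\le C\epsilon$ on $\mathbb R^3$. The constant depends only on $R_0$.*

*Proof.* The operator $\nabla^j\mathcal G$ has the kernel

$$K_j(y,y')=\int_0^1\tau^{j/4-1}\nabla^j\Gamma_{1-\tau}(\tau^{1/4}y-y')\,d\tau .$$

For $y\in B_{R_0}$ we have $|\tau^{1/4}y-y|\le R_0(1-\tau)^{1/4}$. With $r=|y-y'|$, the decay of $\Gamma$ therefore gives

$$|K_1|\le Cr^{-1/2}(1+r)^{-4},\qquad |K_3|\le Cr^{-2}(1+r)^{-4}.$$

Integrating against $F$ proves the bounds for $j=1,3$. The bound for $j=2$ follows by interpolation.

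Now let $\langle\Gamma,F\rangle=0$. For $\tau\le1/2$, the function $(\tau,z)\mapsto\Gamma_{1-\tau}*F(z)$ vanishes at $(0,0)$, has Lipschitz constant $C\epsilon$, and is bounded by $C\epsilon(1+|z|)^{-1}$. Thus

$$|P_\tau F(y)|\le C\epsilon\min\{\tau+\tau^{1/4}|y|,\ (\tau^{1/4}|y|)^{-1}\}.$$

For $\tau\ge1/2$ we have $|P_\tau F|\le C\epsilon(1-\tau)^{-1/2}$. Both bounds have integral at most $C\epsilon$ against $d\tau/\tau$. ∎

### 3.3. General assumptions

- **(A1)** $\Omega\subset\mathbb R^3$ is a smooth bounded domain, $x_0\in\Omega$, and $\varepsilon_T>0$.
- **(A2)** $I\subset\mathbb R$ is a nonempty open interval, and $\Psi\in C^\infty(I)$.
- **(A3)** $\delta_\sigma,D_\sigma,D_M$ are positive constants, and the remaining coefficients are real constants. The functions $g,\mathscr S,f_1,\dots,f_5$ are smooth and bounded together with their derivatives, and $f_5\ge0$.
- **(A4)** The initial values of $\phi_N,\phi_\sigma,\phi_M,\theta$ lie in $C^\infty(\overline\Omega)$ and have zero normal derivative. In the nonlocal model, $k\in L^1(\mathbb R^3)^3$, $\theta_0\in C_c^\infty(\Omega)$ and $\operatorname{supp}\theta_0+\operatorname{supp}k\subset\Omega$.

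### 3.4. Comparison to other results

Designing coefficients so that a singular profile becomes a solution goes back to De Giorgi [5]. It was done for second-order parabolic *systems* by Stará and John [17] and by Mooney [13]. Here the equation is scalar and the only freedom is one function of one variable, so the mobility cannot be read off from a prescribed profile.

We borrow three further ideas:

- Thin poorly conducting layers are studied in [2].
- Rings of many bumps, whose interaction grows with their number, appear in elliptic gluing constructions [6, 18].
- Our passage to bounded domains uses weighted spaces in the manner of Kondrat'ev [11]. It plays the role of the finite-codimension arguments used to truncate self-similar solutions, for instance in [12].

## 4. Singular solutions of the local and nonlocal model

**Definition 1** (Strong solution). A *strong solution* on $[0,T)$ satisfies (2.1)–(2.2) almost everywhere and, for every $t<T$,

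$$\phi_T\in L^2(0,t;H^4)\cap H^1(0,t;L^2),\qquad \phi_\sigma,\phi_M\in L^2(0,t;H^2)\cap H^1(0,t;L^2),$$

$$\phi_N\in L^\infty(0,t;H^1)\cap H^1(0,t;L^2),\qquad \theta\in L^\infty(0,t;H^2)\cap H^1(0,t;L^2).$$

**Theorem 1** (Singularity formation). *Let $I$ be a nonempty open interval. There exist a positive $m\in C^\infty(\mathbb R)$ that is constant near $\pm\infty$, a nonconstant bounded $U\in C^\infty(\mathbb R^3)$, and $\gamma>0$ with the following property.*

*Assume* (A1)–(A2). *For every sufficiently small $T>0$ there is $\phi_{T,0}\in C^\infty(\overline\Omega)$, constant near $\partial\Omega$, for which the classical solution of (2.3) exists on $[0,T)$, takes values in a compact subset of $I$, and satisfies*

$$\Big|\phi_T(x,t)-U\Big(\frac{x-x_0}{\ell(t)}\Big)\Big|\le C\big(\ell(t)+|x-x_0|\big)^\gamma,\qquad \ell(t)=\big(\varepsilon_T^2(T-t)\big)^{1/4}. \tag{4.1}$$

*In particular, $\phi_T$ has no continuous extension to $(x_0,T)$, and for $t$ near $T$,*

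$$|\nabla\phi_T(t)|_{L^\infty}\ge c(T-t)^{-1/4},\qquad|\phi_T(t)|_{H^2}\ge c(T-t)^{-1/8}.$$

The choice $I=(-1,1)$ covers the logarithmic potential. By [3], the dimension cannot be lowered to two in that case.

**Theorem 2** (Tumor model). *Let $m,U,\gamma$ be as in Theorem 1, and assume* (A1)–(A4). *For every sufficiently small $T>0$ there is $\phi_{T,0}\in C^\infty(\overline\Omega)$ such that the local or nonlocal model (2.1)–(2.2) has a strong solution on $[0,T)$ satisfying (4.1). The function $\phi_T$ takes values in a compact subset of $I$, and $\phi_T\in L^\infty(0,T;H^1)$, $\mu\in L^2(0,T;H^1)$.*

Both results follow from the existence of a profile.

**Theorem 3** (Self-similar profile). *There exist a positive $m\in C^\infty(\mathbb R)$, a nonconstant $U\in C^\infty(\mathbb R^3)$, and numbers $R>0$, $c_0<c_1$ such that*

$$\tfrac14y\cdot\nabla U+\operatorname{div}\big(m(U)\nabla\Delta U\big)=0\quad\text{in }\mathbb R^3, \tag{4.2}$$

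$$|\nabla^jU(y)|\le C_j(1+|y|)^{-j}\quad(j\ge0),\qquad \sup_{|y|\ge R}U=c_0 . \tag{4.3}$$

*Moreover, $m=1$ on $(-\infty,c_1]$, and $m$ is constant near $+\infty$.*

## 5. Construction of the profile

Since $\Delta\Gamma(0)<0$ and $\int\Delta\Gamma=0$, we can fix $0<\lambda_-<\lambda_+$ with

$$\Delta\Gamma(\lambda_-e_1)<0<\Delta\Gamma(\lambda_+e_1). \tag{5.1}$$

Further constants are chosen in this order: the number $N$ of droplets; a bound $M$ and numbers $0<\beta_-<\beta_+$; the droplet radius $\epsilon$; and a mollification width.

The constants $c_*,C_*$ depend only on $\lambda_\pm$. The constants $C$ and the symbols $O(\cdot)$, $o(1)$, which refer to $\epsilon\to0$, may also depend on $N,M,\beta_\pm$. All estimates are uniform over the set $\mathcal K$ defined below.

### 5.1. The unknowns

The reference droplet is

$$W_0=\Phi*1_{B_1}-\tfrac13=\begin{cases}\frac16(1-|x|^2),&|x|\le1,\\[1mm] \frac13(|x|^{-1}-1),&|x|\ge1.\end{cases}$$

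Let $\mathcal X\subset C(S^2)$ be the subspace orthogonal to the spherical harmonics of degrees $0$ and $1$. The compact operator

$$K\varphi(\omega)=3\int_{S^2}\Phi(\omega-\omega')\varphi(\omega')\,d\omega'$$

has eigenvalue $3/(2j+1)$ in degree $j$. Its spectral radius on $\mathcal X$ is therefore $3/5$. We fix an equivalent norm $|\cdot|_*$ on $\mathcal X$ in which $K$ has norm at most $4/5$.

Let $\mathcal K$ be the set of tuples $p=(W,b,\lambda,\beta,\rho)$ such that:

- $W$ is even in $x_2$ and $x_3$, with $|W-W_0|_{C^{1,1/4}(\overline B_2)}\le\epsilon^{1/10}$;
- $W|_{S^2}\in\mathcal X$ and $|W|_{S^2}|_*\le\epsilon^{1/2}$;
- $b\in C(\overline B_2;\mathbb R^3)$ is equivariant under the same two reflections, with $|b|\le M$;
- $\lambda\in[\lambda_-,\lambda_+]$, $\beta\in[\beta_-,\beta_+]$ and $\rho\in[10,30]$.

This is a nonempty closed convex subset of $C^1\times C^0\times\mathbb R^3$. Here $W$ is the shape of a droplet, $b$ is the gradient of the surrounding chemical potential, and $\lambda$ is the radius of the ring.

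The mobility $m_{\beta,\rho}$ is a fine mollification of the step function

$$m^0_{\beta,\rho}(w)=\begin{cases}1,&w<0,\\ \epsilon^7/\rho,&0<w<\epsilon^3,\\ \epsilon/\beta,&w>\epsilon^3.\end{cases}$$

### 5.2. Estimates for one droplet

Given $p\in\mathcal K$, set $a=m_{\beta,\rho}(W)$ in $B_2$ and $a=1$ elsewhere. Then $a=1$ outside $B_{5/4}$. Fix a radial $\zeta\in C_c^\infty(B_{7/4})$ with $\zeta=1$ on $B_{3/2}$, and put

$$X=\tfrac14(\lambda e_1+\epsilon x),\qquad H=\zeta(WX-ab),\qquad h=\nabla\zeta\cdot(WX-b).$$

Let $s\in\dot H^1$ be the unique solution of

$$\int a\nabla s\cdot\nabla\varphi=\epsilon^3\int(H\cdot\nabla\varphi+h\varphi)+\tfrac34\epsilon^4\int\zeta W\varphi\qquad\text{for all }\varphi\in\dot H^1. \tag{5.2}$$

If $\operatorname{div}b=X\cdot\nabla W$, then (5.2) reads $\operatorname{div}(a\nabla s)=\epsilon^3\operatorname{div}((1-a)b)$, because $\operatorname{div}X=\frac34\epsilon$. Hence

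$$\operatorname{div}b=X\cdot\nabla W\quad\Longrightarrow\quad\operatorname{div}\big(a(\nabla s+\epsilon^3b)\big)=\epsilon^3X\cdot\nabla W\ \text{ in }B_2. \tag{5.3}$$

We write $D=\{W>0\}$ and $\sigma=|B_1|^{-1}\int_{B_2}s$.

**Lemma 2.** *If $\epsilon$ is small and the mollification is fine enough, then for all $p\in\mathcal K$:*

1. $\sigma=\rho/20+o(1)$;
2. $\big|\,s/\sigma-|B_1||D|^{-1}1_D\big|_{L^4(B_2)}\le C\epsilon^{3/4}$;
3. *$s$ is harmonic for $|x|>7/4$, and $|s|\le C\epsilon^3/|x|$ for $|x|\ge2$;*
4. $c_*\beta\epsilon^2\le-\int_{B_2}s\,\partial_1W\le C_*\beta\epsilon^2$.

*Proof.* In Steps 1–4 we use the step function $m^0_{\beta,\rho}$, and we only assume that $b$ is measurable with $|b|\le M$. Put $\delta=\epsilon^3$ and $A=\epsilon^7/\rho$.

The sets $\{W=0\}$ and $\{W=\delta\}$ are radial graphs. They are $C^1$-close to $S^2$ and at radial distance $O(\delta)$ from each other. They divide $\mathbb R^3$ into an exterior $E$, a layer $\Lambda$ and an interior $D'$, on which $a$ equals $1$, $A$ and $\epsilon/\beta$, respectively. The Sobolev, trace, Poincaré and extension constants of $E$ and $D'$ are uniform.

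**Step 1: a weighted Sobolev inequality.** Let $|\varphi|_a^2=\int a|\nabla\varphi|^2$. Then

$$|\varphi|_{L^6(E)}+|\varphi|_{L^2(\partial E)}\le C|\varphi|_a .$$

Integrating along rays through the layer and using $\delta/A\le C\epsilon^{-4}$, we obtain

$$|\varphi|_{L^2(\partial D')}+\delta^{-1/2}|\varphi|_{L^2(\Lambda)}\le C\epsilon^{-2}|\varphi|_a .$$

Also $|\varphi|_{L^6}\le CA^{-1/2}|\varphi|_a\le C\delta^{-1/2}\epsilon^{-2}|\varphi|_a$. We interpolate between $L^2$ and $L^6$ on $\Lambda$, and use the Poincaré–Sobolev inequality with boundary term on $D'$. This gives

$$|\varphi|_{L^3(B_2)}\le C\epsilon^{-2}|\varphi|_a. \tag{5.4}$$

**Step 2: energy and sup bounds.** We have $|H|^2/a\le C/\epsilon$ everywhere and $|H|\le C\delta$ on $\Lambda$. The function $h$ is bounded and supported in $E$.

Test (5.2) with $\varphi=(\pm s-l)_+$, where $l\ge0$, and let $\omega(l)=|\{\pm s>l\}\cap B_2|$. By Step 1,

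$$|\varphi|_a\le C\big(\epsilon^{5/2}\omega^{1/2}+\epsilon^3\omega^{5/6}+\epsilon^2\omega^{2/3}\big)\le C\epsilon^2\omega(l)^{1/2}.$$

With (5.4), this yields $(l'-l)\,\omega(l')^{1/3}\le C\omega(l)^{1/2}$. Stampacchia's lemma and the case $l=0$ give

$$|s|_{L^\infty(B_2)}\le C,\qquad|s|_a\le C\epsilon^2,\qquad|\nabla s|_{L^1(\Lambda)}\le C\delta^{1/2}A^{-1/2}|s|_a\le C. \tag{5.5}$$

**Step 3: the two sides of the layer.** Let $\vartheta=\min\{1,W_+/\delta\}$, extended by zero outside $B_2$. For $\varphi\in H^1(B_2)$ we have $|\varphi|^2_{L^2(\Lambda)}\le C\delta|\varphi|_{H^1}^2$. Hence $\psi=\vartheta\varphi$ and $\psi=(1-\vartheta)\varphi$ both satisfy

$$|\nabla\psi|_{L^2(\Lambda)}\le C\delta^{-1/2}|\varphi|_{H^1}.$$

By (5.5), if either function is inserted in (5.2), the layer contributes $O(\epsilon^4)|\varphi|_{H^1(B_2)}$ to each side.

First let $\varphi$ be an extension of $s|_E$ and insert $(1-\vartheta)\varphi$. We find $|\nabla s|^2_{L^2(E)}\le C\epsilon^3|\nabla s|_{L^2(E)}$, so

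$$|\nabla s|_{L^2(E)}+|s|_{L^6(E)}\le C\epsilon^3. \tag{5.6}$$

Assertion 3 follows from (5.6), the mean value property and the maximum principle.

Next put $J=\nabla s/(\beta\epsilon^2)$ on $D'$. Inserting $\vartheta\varphi$ and dividing by $\epsilon^3$ gives

$$\int_{D'}J\cdot\nabla\varphi=\frac\lambda4\int_{D'}W\partial_1\varphi+O(\epsilon)|\varphi|_{H^1(D')}\qquad\text{for all }\varphi\in H^1(D').$$

Let $\bar s$ be the mean of $s$ on $D'$. The choice $\varphi=(s-\bar s)/(\beta\epsilon^2)$ shows that $|J|_{L^2}\le C_*$ and

$$\frac\lambda4\int_{D'}WJ_1=|J|_{L^2}^2+O(\epsilon).$$

The choice $\varphi=x_1$ shows that $|J|_{L^2}\ge c_*$. By (5.5) and (5.6),

$$-\int_{B_2}s\,\partial_1W=\int W_+\partial_1s+O(\epsilon^3)=\beta\epsilon^2\int_{D'}WJ_1+O(\epsilon^3).$$

This proves assertion 4. Moreover, $|s-\bar s|_{L^6(D')}\le C\epsilon^2$. Together with (5.5), (5.6) and $|\Lambda|\le C\delta$, this gives

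$$|s-\bar s1_D|_{L^4(B_2)}\le C\epsilon^{3/4}. \tag{5.7}$$

**Step 4: the leak.** Insert $\vartheta$ in (5.2). Since $A/\delta=\epsilon^4/\rho$ and $\int|H||\nabla\vartheta|\le C\delta$, we get

$$\int_\Lambda\nabla s\cdot\nabla W=\tfrac34\rho\int W_++O(\epsilon^2)=\frac\rho{20}|B_1|+o(1).$$

Here we used $\int(W_0)_+=|B_1|/15$. On $\Lambda$ we have $\nabla W=-x/3+o(1)$. By (5.5) and the gradient bounds on $E$ and $D'$, the left side equals

$$-\frac13\int_{B_2}x\cdot\nabla s+o(1)=\int_{B_2}s+o(1).$$

This proves assertion 1. Assertion 2 then follows from (5.7).

**Step 5: mollification.** Fix $\epsilon$. Consider any sequence $p_i\in\mathcal K$ and mollification widths tending to zero. Along a subsequence, $W_i\to W$ in $C^1$, $b_i\to b$ weakly-$*$ in $L^\infty$, and the three scalars converge.

The level sets $\{W=0\}$ and $\{W=\delta\}$ are null sets. So the coefficients converge almost everywhere to the step coefficient, with uniform positive bounds. Consequently $s_i\to s$ weakly in $\dot H^1$, strongly in $L^4(B_2)$, and uniformly on $\partial B_2$.

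All quantities in assertions 1, 2 and 4 therefore converge, and assertion 3 is determined by the values on $\partial B_2$. With slightly relaxed constants, the assertions thus hold uniformly on $\mathcal K$ for all sufficiently fine mollifications. ∎

### 5.3. The field of the ring

Let $Q_j$ be the rotation by $2\pi j/N$ about the third axis, and let $Y_j=\lambda Q_je_1$ for $0\le j<N$. For a function $v$ we write $v_j=v\circ Q_j^{-1}$.

Let $\eta$ be a fixed radial cutoff about $Y_0$, equal to $1$ on $B_1(Y_0)$ and supported in $B_2(Y_0)$. Define

$$S(y)=\frac1{\sigma\epsilon^2}\,s\Big(\frac{y-Y_0}\epsilon\Big),\qquad Z=\Phi*(\eta S),\qquad F=-\Delta\big((1-\eta)S\big)-\tfrac14y\cdot\nabla Z,$$

$$U=\sum_{j=0}^{N-1}(Z+\mathcal GF)_j,\qquad \nu=\langle\Gamma,F\rangle .$$

By (3.3) and $L^*\Gamma=0$,

$$LU=-\sum_j\Delta S_j-N\nu,\qquad\nu=-\langle\Delta\Gamma,S\rangle. \tag{5.8}$$

For $x\in\overline B_2$, define $\Theta$ and $\tilde b$ by

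$$U(Y_0+\epsilon x)=\Phi*(1_{B_2}s/\sigma)(x)+\Theta(x),\qquad\tilde b(x)=\big[\nabla(-\Delta U-S)\big](Y_0+\epsilon x).$$

**Lemma 3.** *There are $N$ and $C_N\ge1$, depending only on $\lambda_\pm$, such that for small $\epsilon$:*

$$|\tilde b|\le C_*N,\qquad|\nabla\Theta|_{C^{1/4}(\overline B_2)}\le C\epsilon^2,\qquad-C_N\epsilon^2\le\partial_1\Theta\le-\epsilon^2,$$

$$\nu=-\epsilon|B_1|\,\Delta\Gamma(\lambda e_1)+o(\epsilon).$$

*Proof.* By Lemma 2, $|s/\sigma-1_{B_1}|_{L^4(B_2)}=o(1)$. Thus $S$ consists of a core on $B_{2\epsilon}(Y_0)$, of mass $\epsilon|B_1|$, and a harmonic tail bounded by $C\epsilon^2/|y-Y_0|$. The formula for $\nu$ follows from (5.8).

The tail contributes at most $C\epsilon^2|\log\epsilon|(1+|y-Y_0|)^{-2}$ to $\nabla Z$. Hence

$$|\nabla Z|\le C_*\epsilon(\epsilon+|y-Y_0|)^{-2}.$$

The first term of $F$ is $O(\epsilon^2)$ and is supported in a fixed annulus. So Lemma 1 applies to $F/C_*$ with $R_0=\lambda_++1$. Near $Y_0$,

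$$-\Delta U-S=\sum_{j\ne0}(\eta S)_j-\sum_j\Delta(\mathcal GF)_j .$$

The first sum is $O(\epsilon^2)$ together with its derivatives. This proves the bound on $\tilde b$.

The function $\Theta$ is the sum of three terms:

- The potential of the tail of $S$. Its gradient in $x$ is $O(\epsilon^3|\log\epsilon|)$ in $C^{1/4}$.
- The sum of the $(\mathcal GF)_j$. By Lemma 1, its gradient in $x$ is at most $C_*N\epsilon^2$, and its Hessian in $x$ is $O(\epsilon^2)$.
- The sum of the $Z_j$ with $j\neq0$. Its Hessian in $x$ is $O(\epsilon^3)$.

The $x_1$-derivative of the third term equals

$$\epsilon^2|B_1|\sum_{j\ne0}\partial_1\Phi(Y_0-Y_j)+o(\epsilon^2)=-\frac{\epsilon^2}{12\lambda^2}\sum_{j=1}^{N-1}\frac1{\sin(\pi j/N)}+o(\epsilon^2).$$

The last sum is at least $\pi^{-1}N\log N$. We choose $N$ so that $N\log N/(12\pi\lambda_+^2)\ge C_*N+2$. The bounds on $\Theta$ follow. ∎

### 5.4. The fixed point

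Fix this $N$, and let $M=C_*N$ be the bound on $\tilde b$ in Lemma 3. With the constants of Lemma 2(4), put

$$\beta_-=\frac{|B_1|}{4C_*},\qquad\beta_+=\frac{4C_N|B_1|}{c_*}.$$

Define

$$\widetilde W(x)=U(Y_0+\epsilon x)-c-\kappa x_1,$$

where $c$ and $\kappa$ make $\widetilde W|_{S^2}$ orthogonal to $1$ and $x_1$. The construction preserves the two reflection symmetries, so $\widetilde W|_{S^2}\in\mathcal X$. Let $\pi$ denote the nearest-point projection onto the relevant parameter interval, and set

$$\mathcal T(p)=\big(\widetilde W,\ \tilde b,\ \pi(\lambda+\nu),\ \pi(\beta-\kappa),\ \pi(\rho+1-\sigma)\big).$$

**$\mathcal T$ maps $\mathcal K$ into itself.** Write $\varphi=W|_{S^2}$. Since $\partial_rW=-\frac13+o(1)$ near $S^2$, the boundary of $D$ is the graph

$$r=1+(3+o(1))\varphi(\omega).$$

Thus $|D\triangle B_1|\le C\epsilon^{1/2}$, and Lemma 2(2) gives $|s/\sigma-1_{B_1}|_{L^4(B_2)}\le C\epsilon^{1/8}$. Convolution with $\Phi$ maps $L^4(B_2)$ into $C^{1,1/4}(\overline B_2)$. With Lemma 3 we obtain

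$$|\widetilde W-W_0|_{C^{1,1/4}}\le C\epsilon^{1/8}\le\epsilon^{1/10}.$$

The map $r\mapsto r^2\Phi(\omega-r\,\cdot)$ is continuous at $r=1$ with values in $L^1(S^2)$, uniformly in $\omega\in S^2$. Integration in polar coordinates therefore gives

$$\Phi*(1_D-1_{B_1})=K\varphi+o(1)|\varphi|_{L^\infty}\quad\text{on }S^2 .$$

Moreover, $\Phi*1_{B_1}$ is constant on $S^2$, and $|B_1|/|D|=1+o(1)$. By Lemma 2(2) and Lemma 3,

$$|\widetilde W|_{S^2}|_*\le\big(\tfrac45+o(1)\big)\epsilon^{1/2}+C\epsilon^{3/4}\le\epsilon^{1/2}.$$

Finally, $|\tilde b|\le M$ by Lemma 3.

Now fix $\epsilon$ and the mollification. The map $\mathcal T$ is continuous. It is also compact: $\widetilde W$ is bounded in $C^{1,1/4}$, and interior elliptic estimates bound $\mathcal GF$ in $W^{4,6}_{\rm loc}$, hence $\tilde b$ in $C^{1/2}$. Schauder's theorem yields a fixed point $p\in\mathcal K$.

**At the fixed point, $\sigma=1$ and $\nu=\kappa=0$.** If $\sigma<1$, then the projection forces $\rho=30$, where $\sigma=\frac32+o(1)$. If $\sigma>1$, then $\rho=10$, where $\sigma=\frac12+o(1)$. Both are impossible, so $\sigma=1$.

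Likewise, $\nu>0$ forces $\lambda=\lambda_+$, and $\nu<0$ forces $\lambda=\lambda_-$. Both contradict (5.1) and Lemma 3, so $\nu=0$.

Differentiate $W=\Phi*(1_{B_2}s)+\Theta-c-\kappa x_1$ in $x_1$ and integrate against $s$ over $B_2$. The self-interaction vanishes because $\partial_1\Phi$ is odd. We obtain the balance of forces

$$\kappa|B_1|=-\int_{B_2}s\,\partial_1W+\int_{B_2}s\,\partial_1\Theta .$$

Since $s=1_{B_1}+o(1)$ in $L^1(B_2)$, the last integral lies between $-2C_N|B_1|\epsilon^2$ and $-\frac12|B_1|\epsilon^2$. By Lemma 2(4), $\kappa<0$ if $\beta=\beta_-$, and $\kappa>0$ if $\beta=\beta_+$. But $\kappa>0$ forces $\beta=\beta_-$, and $\kappa<0$ forces $\beta=\beta_+$. Hence $\kappa=0$.

### 5.5. Proof of Theorem 3

Take the fixed point, and set $m=m_{\beta,\rho}(\cdot-c)$ and $\mu=-\Delta U\in H^1_{\rm loc}$.

Since $\nu=0$, Lemma 1 gives $|\mathcal GF|\le C\epsilon$ everywhere. Hence $U$ is bounded and $c=\frac13+o(1)$. Also $U(Y_0)=\frac12+o(1)$, while $U\le\frac16+o(1)$ outside the balls $B_{2\epsilon}(Y_j)$. So $U$ is nonconstant. Outside these balls $U\le c-\frac17$, whereas $m=1$ on $(-\infty,c-\frac1{14}]$. Inside $B_{2\epsilon}(Y_0)$ we have $U(Y_0+\epsilon x)=c+W(x)$, so $m(U)=a$.

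By (5.8),

$$\Delta\mu=\tfrac14y\cdot\nabla U+\sum_j\Delta S_j .$$

Outside the balls $\overline B_{7\epsilon/4}(Y_j)$ we have $\Delta S_j=0$ and $m(U)=1$, so this is (4.2). In $B_{2\epsilon}(Y_0)$ it says $\Delta(\mu-S)=\frac14y\cdot\nabla U$, that is, $\operatorname{div}b=X\cdot\nabla W$. There we also have

$$\nabla_x\big[\epsilon^2\mu(Y_0+\epsilon x)\big]=\nabla s+\epsilon^3b .$$

Hence (5.3) is (4.2) in this ball. The other balls follow by rotation.

The function $U$ belongs to $W^{2,4}_{\rm loc}\subset C^{1,1/4}_{\rm loc}$. Alternating Schauder estimates for $\operatorname{div}(m(U)\nabla\mu)=\frac14y\cdot\nabla U$ and $-\Delta U=\mu$ show that $U$ is smooth.

Finally, $F^\circ=LU$ belongs to $C_c^\infty$, and $U$ is bounded. Integrating $\tau\partial_\tau P_\tau U=P_\tau F^\circ$ gives, for $j\ge1$,

$$|\nabla^jU(y)|=\Big|\int_0^1\tau^{j/4-1}(\Gamma_{1-\tau}*\nabla^jF^\circ)(\tau^{1/4}y)\,d\tau\Big|\le C_j\int_0^1\frac{\tau^{j/4-1}\,d\tau}{(1+\tau^{1/4}|y|)^{j+1}}\le \frac{C_j'}{(1+|y|)^{j}} .$$

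This proves (4.3). ∎

## 6. Passing to a bounded domain

Equation (4.2) is preserved if $U$ is replaced by an increasing affine function of $U$ and $m$ is changed accordingly. We may therefore assume that the closure of $U(\mathbb R^3)$ lies in $I$.

We rescale time so that $\varepsilon_T=1$, which only changes the other coefficients by constant factors. We put $x_0=0$ and work on the time interval $[-T,0)$, with $T\le1$. Write

$$\ell=(-t)^{1/4},\qquad u_s(x,t)=U(x/\ell).$$

Then $\partial_tu_s+\operatorname{div}(m(u_s)\nabla\Delta u_s)=0$. The linearized operator is $\mathcal P=\partial_t+\Delta^2+\mathcal B$, where

$$\mathcal Bw=\operatorname{div}\big((m(u_s)-1)\nabla\Delta w+m'(u_s)\,w\,\nabla\Delta u_s\big).$$

The coefficients of $\mathcal B$ are supported in the *core* $B_{R\ell}$. For $\gamma\in(0,\frac12)$ we use the norm

$$\|f\|_\gamma^2=\int\ell^{1-2\gamma}|f(t)|_{L^2}^2\,dt .$$

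From now on, $\gamma$ is the exponent given by Lemma 5 in the Appendix. Fix $r>0$ and $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{2r}$. We take $T$ so small that the core lies in $B_r$. Constants are independent of $T$.

### 6.1. The linearized problem

**Lemma 4.** *There is a linear map $f\mapsto w$, acting on functions on $\Omega\times(-T,0)$, such that $\partial_nw=\partial_n\Delta w=0$, the function $w(-T)$ is smooth and constant near $\partial\Omega$, and*

$$\|\mathcal Pw-f\|_\gamma\le CT^{1/8}\|f\|_\gamma, \tag{6.1}$$

$$|w(x,t)|\le C(\ell+|x|)^\gamma\|f\|_\gamma,\qquad|w(t)|_{H^2}\le C\ell^{\gamma-1/2}\|f\|_\gamma, \tag{6.2}$$

$$\|\partial_tw\|_\gamma+\|\nabla^4w\|_\gamma+\|\ell^{-4}w1_{B_{R\ell}}\|_\gamma\le C\|f\|_\gamma. \tag{6.3}$$

*Proof.* Extend $f$ by zero, and let $w^1$ be the solution of $\mathcal Pw^1=f$ on $\mathbb R^3\times(-\infty,0)$ given by Lemma 5. For $t<-T$ it solves a homogeneous parabolic equation with smooth coefficients. Hence $w^1(-T)$ is smooth. The function $\chi w^1$ satisfies (6.2) and (6.3).

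Let $w^2$ solve

$$\partial_tw^2+\Delta^2w^2=f^2:=(1-\chi)f-[\Delta^2,\chi]w^1,\qquad\partial_nw^2=\partial_n\Delta w^2=0,\qquad w^2(-T)=0 .$$

We have $\|f^2\|_\gamma\le C\|f\|_\gamma$ and $|w^2(t)|_{L^2}\le\int|f^2|_{L^2}\,dt\le C\|f\|_\gamma$.

Test the equation with $\ell^{1-2\gamma}\Delta^2w^2$. Since the weight decreases in time,

$$\sup_t\ell^{1/2-\gamma}|w^2|_{H^2}+\|\nabla^4w^2\|_\gamma+\|\partial_tw^2\|_\gamma\le C\|f\|_\gamma .$$

By (3.1),

$$|w^2(t)-w^2(t')|_{L^\infty}\le C\ell^\gamma\|f\|_\gamma\qquad\text{for }\max\{16t,-T\}\le t'\le t .$$

Summing the resulting geometric series gives $|w^2|\le C\|f\|_\gamma$.

The function $f^2$ vanishes on $B_{2r}$. Extend $w^2$ by zero for $t<-T$. Interior estimates then bound each derivative of $w^2$ on $B_r\times[-T,0]$ by $C\|f\|_\gamma$. Set

$$w=\chi w^1+w^2-w^2(0,0).$$

Then $\mathcal Pw-f=\mathcal B(w^2-w^2(0,0))$. This term and $\ell^{-4}(w^2-w^2(0,0))$ are bounded by $C\ell^{-3}\|f\|_\gamma$ on the core. Since

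$$\int_{-T}^0\ell^{1-2\gamma}\ell^{-6}\ell^3\,dt\le CT^{(1-\gamma)/2},$$

all the assertions follow. ∎

### 6.2. Proof of Theorem 1

Set $\bar u=c_0+\chi(u_s-c_0)$. Its values lie in a compact subset of $I$, and $\bar u\le c_0$ outside the core. By (4.3), the error

$$e=\partial_t\bar u+\operatorname{div}(m(\bar u)\nabla\Delta\bar u)=[\Delta^2,\chi](u_s-c_0)$$

is bounded. Also $|\bar u|_{H^2}\le C\ell^{-1/2}$.

Let $\|f\|_\gamma\le\varrho$, let $w$ be given by Lemma 4, and put $u=\bar u+w$. For small $\varrho$, (6.2) shows that $u$ stays in a fixed compact subset of $I$, that $u<c_1$ outside the core, and that

$$|u(t)|_{H^2}\le C\ell^{-1/2}. \tag{6.4}$$

We can write

$$\partial_tu+\operatorname{div}(m(u)\nabla\Delta u)=e+\mathcal Pw+\mathcal Q(w),$$

where $\mathcal Q(w)$ is supported in the core. With $v(y)=w(\ell y,t)$,

$$\ell^4\mathcal Q(w)(\ell y)=\operatorname{div}\Big[\big(m(U+v)-m(U)\big)\nabla\Delta v+\big(m(U+v)-m(U)-m'(U)v\big)\nabla\Delta U\Big].$$

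By (3.2), the $L^2(B_R)$ norm of the right side is at most $C|v|_{L^\infty(B_R)}|v|_{H^4(B_R)}$. Scaling back and using (6.2)–(6.3), we get $\|\mathcal Q(w)\|_\gamma\le C\varrho^2$.

The function $u$ solves (2.3) if $e+\mathcal Pw+\mathcal Q(w)=\mathcal N[u]$, where

$$\mathcal N[u]=\operatorname{div}(m(u)\nabla\Psi'(u)).$$

By (3.2) and (6.4), $|\mathcal N[u]|_{L^2}\le C\ell^{-1/2}$. Hence

$$\sup_{\|f\|_\gamma\le\varrho}\|\mathcal N[u]\|_\gamma\to0\quad\text{as }T\to0. \tag{6.5}$$

Consider the map

$$\mathcal F(f)=f-\mathcal Pw-e-\mathcal Q(w)+\mathcal N[u].$$

It satisfies $\|\mathcal F(f)\|_\gamma\le CT^{1/8}\varrho+C\varrho^2+o(1)$ as $T\to0$. We fix $\varrho$ small and then take $T$ small. Then $\mathcal F$ maps the closed ball of radius $\varrho$ into itself.

If $f_i\to f$ weakly, the Aubin–Lions lemma gives $w_i\to w$ uniformly and in $L^2(H^3)$ on each interval $[-T,t']$ with $t'<0$. So $\mathcal F(f_i)\to\mathcal F(f)$ in distributions, and hence weakly. The ball is weakly compact and metrizable, so the Schauder–Tychonoff theorem gives a fixed point.

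The corresponding $u$ is a strong solution of (2.3). Indeed, $\partial_nu=\partial_n\Delta u=0$ implies $\partial_n\mu=0$. The datum $u(-T)$ is smooth and constant near $\partial\Omega$.

On compact subintervals of $[-T,0)$, the coefficient $m(u)$ is Hölder continuous, and the parabolic Sobolev embedding gives $\nabla u\cdot\nabla\Delta u\in L^{7/3}$. The usual bootstrap by $L^q$ and Schauder estimates then shows that $u$ is smooth for $t<0$.

Estimate (4.1) follows from (6.2). It shows that the oscillation of $u(t)$ on the core stays above a positive constant as $t\to0$. This excludes a continuous extension and gives the gradient bound. The $H^2$ bound follows from $H^2\hookrightarrow C^{1/2}$. Shifting time by $T$ completes the proof. ∎

### 6.3. Proof of Theorem 2

We use the same scheme with a different $\mathcal N$. Given $u$ as above, solve the last four equations of (2.1) with $\phi_T=u$ and the data of (A4) at time $-T$.

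The functions $\phi_N$ and $\theta$ are bounded a priori, so the reaction terms are bounded and Lipschitz. The contraction principle gives a unique solution on $[-T,0]$. The following bounds are uniform in $u$ and $T$.

- By (6.4), $\|\Delta u\|_{L^2L^2}\le CT^{3/8}$. Maximal regularity, applied to $\phi_\sigma-\phi_{\sigma,0}$, gives $\|\phi_\sigma\|_{L^\infty H^1}\le C$ and $\|\phi_\sigma\|_{L^2H^2}\le CT^{3/8}$.
- Differentiating the equation for $\phi_N$ in space gives $\|\phi_N\|_{L^\infty H^1}\le C$.
- The source of the MDE equation is bounded, so $\phi_M$ is bounded in $L^qW^{2,q}$ for every $q<\infty$, and $\nabla\phi_M$ is bounded.
- The formula $\theta=\theta_0\exp(-\int f_5(\phi_M)\,dt)$ shows that $\theta$ is bounded in $L^\infty W^{2,4}$, with $\partial_n\theta=0$.

By (A4), in both models $G(\theta)$ is bounded in $L^\infty(H^1\cap L^\infty)$, and $G(\theta)\cdot n=0$. The boundary conditions for $\phi_T$ thus reduce to $\partial_nu=\partial_n\Delta u=0$.

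Now let

$$
\begin{aligned}
\mathcal N[u]={}&\operatorname{div}\big(m(u)\nabla(\Psi'(u)+\delta_Tu-\chi_C\phi_\sigma)\big)-\operatorname{div}\big(g(u,\phi_N)G(\theta)\big)\\
&+\phi_\sigma f_1(u,\phi_N)-\lambda_T^{\rm apo}u-\lambda_N^{\rm dec}\phi_N .
\end{aligned}
$$

The bounds above show that all terms tend to zero in $L^2L^2$ as $T\to0$, except possibly $m'(u)\nabla u\cdot\nabla\phi_\sigma$. For this term, (3.2) and interpolation give

$$\int|\nabla u|_{L^4}^2|\nabla\phi_\sigma|_{L^4}^2\,dt\le C\int|u|_{H^2}|\phi_\sigma|_{H^2}^{3/2}\,dt\le C\Big(\int_{-T}^0\ell^{-2}\,dt\Big)^{1/4}\to0 .$$

So (6.5) holds. Weak continuity of $\mathcal N$ follows from these bounds, compactness, and uniqueness for the four auxiliary equations. The fixed-point argument of Section 6.2 yields a strong solution satisfying (4.1).

Finally, $|\bar u|_{H^3}^2\le C\ell^{-3}$ and $|w|_{H^3}^2\le C|w|_{H^2}|w|_{H^4}$. Both are integrable in time, by (6.2)–(6.3). Hence $u\in L^2(-T,0;H^3)$, so $\mu\in L^2(-T,0;H^1)$ and $\partial_tu\in L^2(-T,0;(H^1)')$. Pairing $\partial_tu$ with $-\Delta u$ gives $u\in L^\infty(-T,0;H^1)$. ∎

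## 7. Concluding Comments

Smoothness and uniform positivity of the mobility do not suffice for global regularity of the three-dimensional Cahn–Hilliard equation, or of the tumor models built on it. The weak solutions studied in [8] can therefore be singular, even for smooth data and coefficients.

The interval $I$ is arbitrary, so the singularity can have arbitrarily small amplitude. The mobility may also be changed freely outside $I$. For instance, if $\overline I\subset(0,1)$, it may agree with $M_T\phi^2(1-\phi)^2$ near the pure phases.

Our mobility is specially designed, and the ratio of its largest to its smallest value is very large. We do not decide whether the same singularity occurs for a prescribed polynomial mobility, and we make no claim about its stability.

## Appendix: A right inverse for the linearized operator

**Lemma 5.** *There are $\gamma\in(0,\frac12)$ and a linear map $f\mapsto w$, acting on functions on $\mathbb R^3\times(-\infty,0)$ with $\|f\|_\gamma<\infty$, such that $\mathcal Pw=f$. The bounds (6.2) and (6.3) hold, with $|\nabla^2w|_{L^2}$ in place of $|w|_{H^2}$.*

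*Proof.* Put $\tau=-\log(-t)$, $\ w=\ell^\gamma V(x/\ell,\tau)$ and $f=\ell^{\gamma-4}F(x/\ell,\tau)$. Then $\|f\|_\gamma$ is the norm of $F$ in $L^2(\mathbb R^3\times\mathbb R)$, and the equation becomes

$$\big(\partial_\tau-\tfrac\gamma4+A_0+A_1\big)V=F,\qquad A_0=\tfrac14y\cdot\nabla+m(U)\Delta^2 .$$

Here $A_1$ has order three and smooth coefficients supported in $\overline B_R$.

**The resolvent of $A_0$.** Let $-\frac18<\operatorname{Re}z<0$ and $F\in L^2(\mathbb R^3)$. If $(z+A_0)V=F$, then $v=\Delta V$ solves

$$\big(z+\tfrac12+\tfrac14y\cdot\nabla\big)v+\Delta(m(U)\Delta v)=\Delta F. \tag{A.1}$$

On test functions, the real part of the associated quadratic form is

$$\big(\operatorname{Re}z+\tfrac18\big)|v|_{L^2}^2+\int m(U)|\Delta v|^2,$$

which is coercive in $H^2$. Lions' extension of the Lax–Milgram lemma [16, Theorem III.2.1] needs only this coercivity on test functions and continuity of the form in the unknown. It gives a solution $v\in H^2$ of (A.1) for any right side in $H^{-2}$.

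To see uniqueness, test the homogeneous equation with $\bar v$ times a cutoff at radius $r$, and let $r\to\infty$. The resolvent identity then shows that $v$ is analytic in $z$.

Let $V_0$ solve $\Delta V_0=v$ with $\nabla V_0\in L^6$ and $V_0(0)=0$. The function $(z+A_0)V_0-F$ is harmonic, and its absolute value has mean $O(r^{1/2})$ on $B_r$. It is therefore a constant $c$. Then

$$V=R_0(z)F:=V_0-c/z$$

solves $(z+A_0)V=F$ and is analytic in $z$. Using the equation on $B_R$, we obtain, uniformly on closed substrips,

$$|\nabla^2V|_{H^2}+|z|\,|V|_{L^2(B_R)}\le C|F|_{L^2}. \tag{A.2}$$

**The choice of $\gamma$.** By (A.2), $A_1R_0(z)$ is compact on $L^2$. By interpolation, its norm is $O(|z|^{-1/4})$ as $|\operatorname{Im}z|\to\infty$.

We apply the analytic Fredholm theorem [14, Theorem VI.14]. It states that an analytic family "identity plus compact" on a connected open set, if invertible at one point, is invertible outside a discrete set. So $1+A_1R_0(z)$ fails to be invertible at only finitely many points of each closed substrip.

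Choose $\gamma\in(0,\frac12)$ so that the line $\operatorname{Re}z=-\gamma/4$ contains none of them. On this line, $R_0(z)(1+A_1R_0(z))^{-1}$ is a right inverse of $z+A_0+A_1$ and satisfies (A.2) uniformly.

**The time-dependent problem.** The Fourier transform in $\tau$ and Plancherel's theorem now give a solution $V$, which we may take real, with

$$\int\big(|\nabla^2V|^2_{H^2}+|V|^2_{L^2(B_R)}+|\partial_\tau V|^2_{L^2(B_R)}\big)\,d\tau\le C\|f\|_\gamma^2 .$$

In the original variables this gives (6.3), where $\partial_tw$ is estimated from the equation.

Since $L^2(H^4)\cap H^1(L^2)\hookrightarrow C(H^2)$ on $B_R$, we get $|w|\le C\ell^\gamma\|f\|_\gamma$ on the core. Apply the embedding $L^2(H^2)\cap H^1(H^{-2})\hookrightarrow C(L^2)$ to $\Delta w$ on the rescaled intervals $[16t,t]$. This gives

$$|\nabla^2w(t)|_{L^2}\le C\ell^{\gamma-1/2}\|f\|_\gamma .$$

Moreover, $|w(t)-w(16t)|_{L^2}\le C\ell^{\gamma+3/2}\|f\|_\gamma$ by (6.3). Hence (3.1) yields

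$$|w(t)-w(16t)|_{L^\infty}\le C\ell^\gamma\|f\|_\gamma .$$

We sum these estimates backward in time until $x$ lies in the core. This gives $|w(x,t)|\le C(\ell+|x|)^\gamma\|f\|_\gamma$. ∎
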